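\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\gate}{\mathfrak g}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PSL}{\operatorname{PSL}}

\title{On the Failure of the Hopf Property and of Equational Noetherianity in Hierarchically Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

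\begin{document}
\maketitle

\begin{abstract}
We construct a torsion-free, cocompactly cubulated, colorable hierarchically hyperbolic group which is not Hopfian. We also construct a cocompact lattice in a product of two trees which is not equationally noetherian, and in which solvability of equations is undecidable.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper asks how much of the theory of equations over hyperbolic groups extends to all hierarchically hyperbolic groups.

Let $F_n$ be the free group on $x_1,\dots,x_n$ and let $\Gamma$ be a group. A subset $\Sigma\subseteq F_n$ is a \emph{system of equations}. Its solution set $V_\Gamma(\Sigma)\subseteq\Gamma^n$ consists of the tuples on which every word of $\Sigma$ vanishes. Systems \emph{with coefficients} are subsets of $\Gamma*F_n$, and the \emph{Diophantine problem} in $\Gamma$ is to decide whether a given finite system with coefficients has a solution.

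\begin{defn}
The group $\Gamma$ is \textbf{equationally noetherian} if every system $\Sigma\subseteq F_n$ has the same solution set as one of its finite subsystems. It is \textbf{Hopfian} if every surjective endomorphism of $\Gamma$ is injective.
\end{defn}

For finitely generated groups the first property implies the second. Indeed, suppose that $q\colon F_n\to\Gamma$ and $\Phi\colon\Gamma\to\Gamma$ are onto and that $\Phi$ is not injective. Then the kernels of the maps $\Phi^j\circ q$ strictly increase, and their union is a system equivalent to none of its finite subsystems.

Hyperbolic groups are Hopfian and equationally noetherian \cite{Se99,Se09,RW}, and their Diophantine problem is decidable \cite{RS,DG}. Right-angled Artin groups have the same three properties \cite{BMR,DM}.

\subsubsection*{Hierarchically hyperbolic groups}

Behrstock, Hagen and Sisto \cite{BHS1,BHS2} introduced hierarchically hyperbolic groups (HHGs) as a common setting for hyperbolic groups, mapping class groups and many cubulated groups. An HHG comes with a set of \emph{domains}, each carrying a hyperbolic space, and two distinct domains are nested, orthogonal or transverse. The HHG is \textbf{colorable} if some subgroup of finite index has finitely many orbits of domains, each consisting of pairwise transverse domains.

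Building on Groves and Hull \cite{GH}, Ohana \cite{Oh} proved that a colorable HHG is equationally noetherian, and therefore Hopfian, provided that it is \emph{strictly acylindrical}. He points out that this hypothesis is a limiting one. Mangioni and Sisto \cite{MS} used hierarchical hyperbolicity in a different way to prove the Hopf property for many Artin groups. These results raise the question of whether all HHGs, or all colorable ones, are equationally noetherian or at least Hopfian. We show that they are not.

\begin{thm}\label{thm:main}
There is a torsion-free colorable HHG which is not Hopfian. It acts freely and cocompactly on a $3$-dimensional CAT(0) cube complex.
\end{thm}

Ohana first treats groups acting geometrically on a product of hyperbolic spaces. Without acylindricity, the theory of equations breaks down already in that case.

\begin{thm}\label{thm:product}
There is a colorable HHG $G$, acting freely and cocompactly on a product of two locally finite regular trees, such that:
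\begin{enumerate}
\item $G$ is not equationally noetherian, and its first-order theory is not stable;
\item the Diophantine problem in $G$ is undecidable.
\end{enumerate}
\end{thm}

For comparison, torsion-free hyperbolic groups are stable \cite{Se13}. Equational noetherianity also underlies the theorem of Fujiwara and Sela \cite{FS} that the growth rates of a hyperbolic group, taken over all finite generating sets, form a well-ordered set. Together with work of Sambusetti \cite{Sa}, Theorem \ref{thm:main} shows that this does not extend either.

\begin{cor}\label{cor:growth}
There is a torsion-free, cocompactly cubulated, colorable HHG whose set of exponential growth rates has no least element.
\end{cor}

The closest earlier example to Theorem \ref{thm:main} is Wise's non-Hopfian automatic CAT(0) group \cite{Wi96}. It is built by gluing along three different directions in a flat, so its geometry is not cubical. Lattices in products of trees which are not residually finite were found by Wise \cite{Wi07} and by Burger and Mozes \cite{BM}. We know of no non-Hopfian HHG in the literature.

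As in the examples of Baumslag--Solitar \cite{BSo} and Wise, we start from an endomorphism which raises generators to a power, and we add a stable letter which conjugates missing elements into the image. In place of a free abelian group we use an irreducible arithmetic lattice $\Delta$ of characteristic $3$ in a product of two trees, and the endomorphism is a Frobenius map. To retain hierarchical hyperbolicity, the stable letter glues an entire factor tree to a subtree whose translates are disjoint. Providing such a subtree, with its group inside the image, costs extra generators, which must in turn lie in the image. We recover them by bending the Frobenius map along a splitting of $\Delta$. Irreducibility is what makes this step work: the pointwise stabilizers of two disjoint segments of a line in a factor tree generate a subgroup of index two in $\Delta$.

Section \ref{sec:cube} gives a local criterion for a cubulated group to be a colorable HHG. Section \ref{sec:product} proves Theorem \ref{thm:product}. Section \ref{sec:general}, which does not depend on Section \ref{sec:product}, proves Theorem \ref{thm:main} and Corollary \ref{cor:growth}.

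\begin{rem}
We assume that the reader knows Bass--Serre theory and the basics of CAT(0) cube complexes. The axioms of HHGs enter only through Theorem \ref{thm:BHS}.
\end{rem}

\section{Colored Cube Complexes and Factor Systems}\label{sec:cube}

\subsection{Factor Systems}

Actions on cube complexes are by cubical automorphisms. An action is \emph{geometric} if it is proper and cocompact.

Let $X$ be a CAT(0) cube complex and let $F,F'$ be convex subcomplexes. They are \emph{parallel} if the same hyperplanes cross them. Write $\gate_F\colon X\to F$ for the gate map. We use the following standard properties; see \cite[Section 2]{BHS1} and \cite{HS}.

\begin{fact}\label{fact:gates}
\begin{enumerate}
\item If $F$ and $F'$ are parallel, there is a cubical embedding $F\times[0,l]\to X$, for some $l\ge0$, taking $F\times\{0\}$ to $F$ and $F\times\{l\}$ to $F'$.
\item The subcomplex $\gate_F(F')$ is convex, and the hyperplanes crossing it are those crossing both $F$ and $F'$. In particular it is parallel to $\gate_{F'}(F)$.
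\item An edge which has an endpoint in $F$, and whose hyperplane crosses $F$, lies in $F$.
\end{enumerate}
\end{fact}

\begin{defn}[{\cite[Definition 8.1]{BHS1}}]
A \textbf{factor system} is a set $\mathfrak F$ of nonempty convex subcomplexes of $X$ such that:
\begin{enumerate}
\item $X\in\mathfrak F$;
\item the number of members of $\mathfrak F$ containing a given vertex is uniformly bounded;
\item every convex subcomplex which is parallel to a combinatorial hyperplane, and is not a point, belongs to $\mathfrak F$;
\item there is $\xi$ such that, for all $F,F'\in\mathfrak F$, either $\gate_F(F')\in\mathfrak F$ or $\gate_F(F')$ has diameter less than $\xi$.
\end{enumerate}
\end{defn}

\begin{thm}[{\cite[Section 8 and Remark 13.2]{BHS1}; see also \cite{BHS2,HS}}]\label{thm:BHS}
Suppose that $\Gamma$ acts geometrically on $X$ and preserves a factor system $\mathfrak F$. Then $\Gamma$ is an HHG whose domains are the parallelism classes $[F]$ of members of $\mathfrak F$. The domain $[F]$ is nested in $[F']$ when $F$ is parallel to a subcomplex of $F'$. The two are orthogonal when parallel copies of $F$ and $F'$ are the factors of a convex product subcomplex.
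\end{thm}

Our complexes will be built by the usual gluing construction.

\begin{fact}[{\cite[II.11.18 and II.11.21]{BH}}]\label{fact:gluing}
Let $\Gamma$ be an amalgam or an HNN extension. Suppose that each vertex group acts geometrically on a CAT(0) cube complex. Suppose also that the edge group acts geometrically on a complex $C$ which, at each end of the edge, embeds equivariantly in the vertex complex as a convex subcomplex. Join copies of the vertex complexes by copies of $C\times[0,1]$, following the Bass--Serre tree. The result is a CAT(0) cube complex on which $\Gamma$ acts geometrically.
\end{fact}

\subsection{A Local Criterion for Colorability}

\begin{defn}
Let $\Xi$ be a finite simple graph, whose vertices we call colors. A \textbf{$\Xi$-coloring} of $X$ assigns a color to each edge of $X$ so that:
\begin{itemize}
\item opposite edges of a square have the same color;
\item two distinct edges with a common vertex span a square if and only if their colors are adjacent in $\Xi$.
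\end{itemize}
An action of $\Gamma$ on $X$ \textbf{respects} the coloring if the coloring is equivariant for some action of $\Gamma$ on $\Xi$.
\end{defn}

Many edges at one vertex may have the same color, so this is weaker than specialness. The construction of factor systems for special complexes in \cite[Section 8]{BHS1} nevertheless adapts to it.

\begin{prop}\label{prop:criterion}
If $\Gamma$ acts geometrically on a CAT(0) cube complex $X$ with at least one edge and respects a $\Xi$-coloring, then $\Gamma$ is a colorable HHG.
\end{prop}

\begin{proof}
For a set $\Theta$ of colors, consider the union of the cubes all of whose edges have colors in $\Theta$. Call its components \emph{$\Theta$-components}. Their links are full subcomplexes of the links of $X$, so they are convex. Let $\mathfrak F$ consist of all $\Theta$-components, for all $\Theta$, which contain an edge. This set is $\Gamma$-invariant and contains $X$, and each vertex lies in at most $2^{|\Xi|}$ of its members.

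Let $\Theta(F)$ be the set of colors occurring in a subcomplex $F$. A convex subcomplex $F$ with an edge belongs to $\mathfrak F$ exactly when it contains every edge which meets it and has its color in $\Theta(F)$.

Suppose that $F$ and $F'$ are parallel, and take $F\times[0,l]$ as in Fact \ref{fact:gates}(1). The color of the edge $\{y\}\times[j,j+1]$ does not depend on the vertex $y\in F$, so it is adjacent to every color in $\Theta(F)=\Theta(F')$. Pushing an edge across $l$ successive squares gives:
\begin{itemize}
\item[$(*)$] every edge which meets $F$ and has its color in $\Theta(F)$ is dual to the same hyperplane as an edge which meets $F'$.
\end{itemize}

Let $F$ be parallel to $F'\in\mathfrak F$, and let $e$ be an edge meeting $F$ with color in $\Theta(F)$. The edge provided by $(*)$ lies in $F'$. Hence the hyperplane of $e$ crosses $F'$, and so also $F$. By Fact \ref{fact:gates}(3), $e\subseteq F$. Thus $\mathfrak F$ is closed under parallelism. A combinatorial hyperplane bounding the carrier of a hyperplane of color $c$ is a $\Theta$-component, where $\Theta$ is the set of neighbors of $c$. This proves axiom (3).

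Next let $F,F'\in\mathfrak F$ and suppose that $P=\gate_F(F')$ contains an edge. Then $\Theta(P)\subseteq\Theta(F)\cap\Theta(F')$. An edge $e$ meeting $P$ with color in $\Theta(P)$ therefore lies in $F$. By $(*)$ it is dual to the same hyperplane as an edge meeting $\gate_{F'}(F)$, and that edge lies in $F'$. So the hyperplane crosses $P$, and $e\subseteq P$. Hence $P\in\mathfrak F$, which proves axiom (4) with $\xi=1$.

By Theorem \ref{thm:BHS}, $\Gamma$ is an HHG. Let $\Gamma'$ be the kernel of its action on $\Xi$. It has finite index, so it has finitely many orbits in $\mathfrak F$. If $F,F'\in\mathfrak F$ lie in one $\Gamma'$-orbit, then $\Theta(F)=\Theta(F')$. Their classes are not orthogonal, since no color is adjacent to itself. If $F$ is parallel to $F''\subseteq F'$, then $F''$ and $F'$ are both $\Theta(F)$-components, so they are equal and $[F]=[F']$. Thus distinct domains in one $\Gamma'$-orbit are transverse.
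\end{proof}

\section{Product Diagram Case}\label{sec:product}

\subsection{Basic Definitions}

We take eight \emph{horizontal} letters
\[
p_{i,\alpha}\quad(i=1,2,\ \alpha\in\F_3),\qquad z_1,\ z_2,
\]
and six \emph{vertical} letters $c_0,c_1,c_2,c_3,d_1,d_2$. For $i=1,2$, fix a bijection $\beta\mapsto c_{i,\beta}$ from $\F_3$ to $\{c_0,c_1,c_2,c_3\}\smallsetminus\{c_i\}$.

\begin{defn}
The group $G$ is generated by these letters, with one relation $pc=c'p'$ for each horizontal letter $p$ and each vertical letter $c$. The relations are
\[
p_{i,\alpha}\,c_{i,\beta}=c_{i,\beta+\alpha}\,p_{i,\alpha-\beta},
\qquad
p_{i,\alpha}\,d_{3-i}=d_{3-i}\,p_{i,\alpha+1},
\]
and $pc=cp$ for all remaining pairs $(p,c)$.
\end{defn}

The first family describes a linear bireversible automaton, of the kind studied in \cite{BDR}. In that family, each of the pairs
\[
(\alpha,\beta),\quad(\alpha,\beta+\alpha),\quad(\alpha-\beta,\beta),\quad(\alpha-\beta,\beta+\alpha)
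\]
determines $(\alpha,\beta)$. It follows that, as we run through all the relations $pc=c'p'$, each of $(p,c)$, $(p,c')$, $(p',c)$ and $(p',c')$ runs exactly once through all pairs of a horizontal and a vertical letter. So the presentation complex is a one-vertex square complex whose link is a complete bipartite graph.

We recall what this implies \cite{BM,Wi07}. The horizontal letters freely generate a subgroup $G_h$, and the vertical letters freely generate a subgroup $G_v$. The universal cover is the product of their Cayley trees. Each element of $G$ factors uniquely in $G_hG_v$, and uniquely in $G_vG_h$. The rule
\[
hx=(h\cdot x)\,h'\qquad(h,h'\in G_h,\quad x,\ h\cdot x\in G_v)
\]
defines an action of $G_h$ on the Cayley tree of $G_v$ which fixes $1$. In particular this action preserves word length.

Color the edges of the product as horizontal or vertical, with $\Xi$ a single edge. Proposition \ref{prop:criterion} shows that $G$ is a colorable HHG.

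For $i=1,2$, let $G_i\le G_h$ be generated by $z_1,z_2$ and the three letters $p_{i,\alpha}$.

\begin{lem}\label{lem:centralizers}
The subgroups $G_v$, $G_h$ and $G_i$ are the centralizers in $G$ of $\{z_1,z_2\}$, $\{d_1^3,d_2^3\}$ and $\{d_i,d_{3-i}^3\}$ respectively.
\end{lem}

\begin{proof}
The letters $z_1,z_2$ commute with $G_v$ and have trivial common centralizer in the free group $G_h$. Since $G=G_hG_v$, the first claim follows.

Conjugation by $d_i$ induces a permutation of order $3$ of the horizontal letters. So $d_1^3,d_2^3$ commute with $G_h$, and the second claim follows in the same way. Finally, a reduced horizontal word commutes with $d_i$ exactly when each of its letters does, that is, when it lies in $G_i$.
\end{proof}

By a \emph{positive word} we mean a word in $c_0,c_1,c_2,c_3$ without inverses, possibly empty. For $x,y\in G_v$, write $x\sim_i y$ if $x$ and $y$ lie in one $G_i$-orbit.

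\begin{lem}\label{lem:orbits}
Let $x$ be a positive word. Then $x\sim_i y$ if and only if $y$ is a positive word of the same length in which $c_i$ occupies the same positions as in $x$.
\end{lem}

\begin{proof}
The letters $z_1,z_2$ act trivially. The letter $p_{i,\alpha}$ leaves the occurrences of $c_i$ in place. If the other letters of $x$ are $c_{i,\beta_0},\dots,c_{i,\beta_{n-1}}$, in this order, then it replaces $\beta_j$ by $\beta_j+\alpha-\sum_{l<j}\beta_l$. Encode these letters as $\xi=\sum\beta_jt^j\in\F_3[t]/(t^n)$. The action of $p_{i,\alpha}$ becomes the bijection
\[
\xi\longmapsto f\xi+\frac{\alpha}{1-t},\qquad\text{where } f=1-\frac{t}{1-t}.
\]
The group generated by these maps contains multiplication by $f$ and translation by $1/(1-t)$. It therefore contains the translations by all $f^j/(1-t)$, and hence by all $(f-1)^j/(1-t)$. The latter elements span $\F_3[t]/(t^n)$, so the group is transitive.
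\end{proof}

\subsection{Proof of Non-noetherianity and Undecidability}

\begin{proof}[Proof of Theorem \ref{thm:product}(1)]
Let $C_n$ be the centralizer of the set
\[
\{c_0^jd_i^3c_0^{-j}\mid 0\le j\le n,\ i=1,2\}.
\]
By Lemma \ref{lem:centralizers}, $C_n=\bigcap_{j=0}^n c_0^jG_hc_0^{-j}$. This is the group of elements of $G_h$ fixing the vertices $1,c_0,\dots,c_0^n$. By Lemma \ref{lem:orbits}, some $h_n\in G_1$ takes $c_0^{n+1}$ to $c_0^nc_3$. Thus $h_n\in C_n\smallsetminus C_{n+1}$.

A stable group has no infinite strictly descending chain of centralizers \cite{BSa}, so $G$ is not stable. Moreover, consider the system
\[
\{\,[x,\,y^jw_iy^{-j}]\mid j\ge0,\ i=1,2\,\}
\]
in the variables $x,y,w_1,w_2$. The tuple $(h_n,c_0,d_1^3,d_2^3)$ solves the equations with $j\le n$, but does not solve the whole system. So $G$ is not equationally noetherian.
\end{proof}

For the second part we define multiplication through least common multiples, following J.~Robinson \cite{Ro}. Encodings of arithmetic by word equations with extra predicates go back to B\"uchi and Senger \cite{BuS}.

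\begin{proof}[Proof of Theorem \ref{thm:product}(2)]
Call a relation on $G$ \emph{Diophantine} if it is a projection of the solution set of a finite system with coefficients. By Lemma \ref{lem:centralizers}, the subgroups $G_v,G_h,G_1,G_2$ are Diophantine. So is $\sim_i$, since for $x,y\in G_v$ it says that $hx=yh'$ for some $h\in G_i$ and $h'\in G_h$.

The set $\{c_0^n\mid n\ge0\}$ is Diophantine. Indeed, the powers of $c_0$ are the elements of $G_v$ commuting with $c_0$. If $n\ge0$ then $c_0^nc_1\sim_2c_0^{n+1}$, by Lemma \ref{lem:orbits}. If $n<0$ this fails, because the two elements have different lengths.

Let $m,n\ge0$. We claim that $n+1=(m+1)(m+2)$ if and only if there are $w,y_1,y_2\in G_v$ with
\begin{equation}\label{eq:lcm}
c_0^n\sim_2y_1\sim_1w\sim_2y_2,\qquad[y_1c_1,\,c_0^mc_1]=1,\qquad[y_2c_2,\,c_0^{m+1}c_2]=1.
\end{equation}
Assume \eqref{eq:lcm}. By Lemma \ref{lem:orbits}, the elements $y_1,w,y_2$ are positive words of length $n$. As $c_0^mc_1$ is not a proper power in $G_v$, the word $y_1c_1$ is a positive power of it. Hence $m+1$ divides $n+1$, and $c_1$ occurs in $y_1$, and so in $w$, exactly at the positions in $\{1,\dots,n\}$ divisible by $m+1$. In the same way $m+2$ divides $n+1$, and $c_2$ occurs in $w$ exactly at the positions divisible by $m+2$. No position carries both letters. So $n+1$ is the least common multiple of $m+1$ and $m+2$, which is their product.

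Conversely, suppose that $n+1=(m+1)(m+2)$. Define $y_1,y_2$ by
\[
y_1c_1=(c_0^mc_1)^{m+2},\qquad y_2c_2=(c_0^{m+1}c_2)^{m+1}.
\]
Let $w$ be the word of length $n$ with $c_1$ at the multiples of $m+1$, with $c_2$ at the multiples of $m+2$, and with $c_0$ elsewhere. Then \eqref{eq:lcm} holds by Lemma \ref{lem:orbits}. This proves the claim.

Represent $n\ge0$ by $c_0^n$. Addition is then the group law, and the graph of $m\mapsto m^2+3m+1$ is Diophantine. Hence so are the graphs of squaring and, by $(m+n)^2=m^2+2mn+n^2$, of multiplication. Any polynomial equation over the nonnegative integers can thus be effectively converted into a finite system over $G$ which is solvable exactly when the equation is. Solvability of such polynomial equations is undecidable \cite{Ma}.
\end{proof}

\section{General Diagram Case}\label{sec:general}

We now construct the non-Hopfian group. Subsection \ref{subsec:lattice} describes the arithmetic lattice and its Frobenius map. Subsection \ref{subsec:group} defines the group, Subsection \ref{subsec:complex} shows that it is a colorable HHG, and Subsection \ref{subsec:proof} constructs the endomorphism. The notation of Section \ref{sec:product} is no longer in force.

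\subsection{A Lattice with a Frobenius Endomorphism}\label{subsec:lattice}

The lattice below belongs to the family of Stix and Vdovina \cite{SV}, in the form used in \cite{RSV}. The relations between $p$-th powers of the generators of such lattices were exploited, for a different purpose, in \cite{Bo}. We include proofs of the properties that we need.

Let $R=\F_9[\tau]$ be the twisted polynomial ring with $\tau z=\bar z\tau$, where $\bar z=z^3$. Put $t=\tau^2$. The center of $R$ is $\F_3[t]$, and $R$ is an order in a quaternion algebra over $\F_3(t)$. For $x,y\in\F_9[t]$, the element $x+y\tau$ has reduced trace $x+\bar x$ and reduced norm
\[
\nrd(x+y\tau)=x\bar x-ty\bar y .
\]
Thus the degree of $\nrd(r)$ in $t$ equals the degree of $r$ in $\tau$.

The rings $R/(1-t)$ and $R/(1+t)$ are quaternion algebras over $\F_3$, hence matrix algebras. So the completions of $R$ at $1-t$ and at $1+t$ are the rings of $2\times2$ matrices over the corresponding valuation rings. Let $T_h$ and $T_v$ be the Bruhat--Tits trees at these two places \cite[II.1]{Ser}. They are $4$-regular, and the completions of $R$ determine base vertices $o\in T_h$ and $v_0\in T_v$. At either place, an element $r\in R$ which is not divisible by the uniformizer moves the base vertex a distance equal to the valuation of $\nrd(r)$.

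Setting $\tau=0$ gives a ring homomorphism $R[(1-t^2)^{-1}]\to\F_9$, which we call the constant term.

\begin{defn}
Let $\Delta$ be the group of units of $R[(1-t^2)^{-1}]$ with constant term $1$, modulo those which lie in $\F_3(t)$. It acts on $T_h\times T_v$. Let $A\le\Delta$ be the stabilizer of $v_0$, and let $\Delta^+\le\Delta$ be the subgroup preserving the parity of the vertices of $T_v$.
\end{defn}

For $z\in\F_9^\times$ put $\gamma_z=1+z\tau$. Then $\gamma_z\gamma_{-z}=\nrd(\gamma_z)=1-z\bar zt$, with $z\bar z=\pm1$. So $\gamma_z$ defines an element of $\Delta$, with inverse $\gamma_{-z}$. Choose $\iota\in\F_9$ with $\iota^2=-1$, and set
\[
a_1=\gamma_1,\qquad a_2=\gamma_\iota,\qquad b=\gamma_{1+\iota},\qquad v_j=b^jv_0\quad(j\in\Z).
\]

\begin{prop}\label{prop:lattice}
\begin{enumerate}
\item $\Delta$ is torsion-free and acts simply transitively on the vertices of $T_h\times T_v$. The group $A$ is free on $a_1,a_2$, with Cayley tree $T_h$. The $v_j$ are the consecutive vertices of a line in $T_v$.
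\item $\Delta^+$ acts transitively on the geodesic paths in $T_v$ of any given length whose initial vertex has a given parity.
\item The action of $A$ on the neighbors of $v_0$ gives a surjection $\rho\colon A\to S_4$.
\item There is an endomorphism $\varphi$ of $\Delta$ such that
\[
\varphi(a_1)=a_1^{81},\qquad\varphi(a_2)=a_2^{81},\qquad\varphi(b)=b^{81},
\]
and $\rho(\varphi(a))=\rho(a)$ for all $a\in A$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Each element of $\Delta$ has a unique representative $r\in R$ which has constant term $1$ and is divisible by neither $1-t$ nor $1+t$. We have $\nrd(r)=(1-t)^m(1+t)^n$, where $m=d(o,ro)$ and $n=d(v_0,rv_0)$. If $m=n=0$ then $r$ has degree $0$, so $r=1$. Hence $(o,v_0)$ has trivial stabilizer.

The four $\gamma_z$ with $z\bar z=1$ therefore take $(o,v_0)$ to its four neighbors in $T_h\times\{v_0\}$. The four with $z\bar z=-1$ take it to its four neighbors in $\{o\}\times T_v$. So the action on vertices is simply transitive. It follows that $T_h$ is the Cayley graph of $A$ with respect to $a_1^{\pm1},a_2^{\pm1}$. Likewise $T_v$ is the Cayley graph of the stabilizer of $o$ with respect to the other four elements, among which are $b^{\pm1}$. This gives the statements about $A$ and the $v_j$.

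A finite subgroup of $\Delta$ preserves a cell and acts freely on its vertices, so its order divides $4$. An element of order $2$ would have a representative of reduced trace $0$. But the reduced trace of $r$ has constant term $2$. So $\Delta$ is torsion-free.

(2) The algebra splits at $1-t$. By strong approximation (\cite[Th\'eor\`eme III.4.3]{Vi}, \cite{Pr}), the elements of reduced norm $1$ in $R[(1-t^2)^{-1}]$ are dense in $\SL_2$ of the completion of $\F_3(t)$ at $1+t$. Those with constant term $1$ form a subgroup of finite index. This subgroup is still dense, because $\SL_2$ of an infinite field has no proper subgroup of finite index. Its image in $\Delta$ lies in $\Delta^+$. The group $\SL_2$ is transitive on the paths in question, with open stabilizers, so every dense subgroup is transitive too.

(3) The map $\rho$ is reduction modulo $1+t$, with values in $\PGL_2(\F_3)\cong S_4$. By the density just proved, its image contains $\PSL_2(\F_3)$. Also $\nrd(a_1)=1-t$ reduces to $-1$, which is not a square in $\F_3$. So $\rho$ is onto.

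(4) Consider the ring endomorphism of $R$ which fixes $\F_9$ and sends $\tau$ to $\tau^{81}$. It sends $1\pm t$ to $(1\pm t)^{81}$ and preserves constant terms and the center, so it induces an endomorphism $\varphi$ of $\Delta$. In characteristic $3$,
\[
\gamma_z^{81}=1+(z\tau)^{81}=1+(z\bar zt)^{40}z\tau=1+z\tau^{81}=\varphi(\gamma_z).
\]
Finally $\tau^{81}=t^{40}\tau\equiv\tau$ modulo $1+t$, which gives $\rho\circ\varphi=\rho$ on $A$.
\end{proof}

For $i\le j$, let $P(i,j)\le\Delta^+$ be the pointwise stabilizer of the segment $[v_i,v_j]$. Thus $A=P(0,0)$, and enlarging the segment shrinks the group.

\begin{lem}\label{lem:generation}
If $p\le q<r\le s$, then $P(p,q)$ and $P(r,s)$ generate $\Delta^+$.
\end{lem}

\begin{proof}
After enlarging the segments we may assume that $p<q$ and $r<s$. Let $L\le\Delta^+$ be the subgroup generated. It contains $P(p,j)$ for all $j\ge q$, and $P(j,s)$ for all $j\le r$. By Proposition \ref{prop:lattice}(2), the first of these is transitive on the neighbors of $v_j$ other than $v_{j-1}$. The second is transitive on the neighbors of $v_j$ other than $v_{j+1}$.

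For $j=q$ and $j=q+1$ both groups are available, so the stabilizer of $v_j$ in $L$ is transitive on all four neighbors of $v_j$. Hence $L$ is transitive on the edges of $T_v$.

Let $\lambda\in\Delta^+$. After multiplying on the left by an element of $L$, we may assume that $\lambda$ fixes $v_q$ and $v_{q+1}$. If $\lambda$ fixes $v_q,\dots,v_j$, with $j>q$, then multiplying on the left by a suitable element of $P(p,j)$ makes it fix $v_{j+1}$ as well. After finitely many steps we reach $\lambda\in P(q,s)\le L$.
\end{proof}

\subsection{Construction of the Group}\label{subsec:group}

Number the neighbors of $v_0$ by $1,2,3,4$, so that $v_{-1}$ and $v_1$ receive the numbers $3$ and $4$. Then
\[
P(-1,1)=\rho^{-1}\langle(1\,2)\rangle .
\]
Regard $S_4$ as the subgroup of $S_6$ fixing $5$ and $6$, and put $\sigma=(3\,5)(4\,6)$. We use three facts: $\sigma$ commutes with $(1\,2)$, the transposition $(5\,6)$ commutes with $S_4$, and
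\begin{equation}\label{eq:S6}
\langle S_4,\ \sigma S_4\sigma^{-1}\rangle=S_6 .
\end{equation}

\paragraph{The group $H$.}
Let
\[
H=\langle A,k\mid [k,a]=1\text{ for all }a\in P(-1,1)\rangle .
\]
This is a torsion-free HNN extension of $A$. The map $\rho$ extends to a surjection $\chi\colon H\to S_6$ with $\chi(k)=\sigma$. Since $\rho\circ\varphi=\rho$, the map $\varphi$ sends $P(-1,1)$ into itself. So $\varphi|_A$ extends to an endomorphism $\varphi_H$ of $H$ fixing $k$, and $\chi\circ\varphi_H=\chi$.

\paragraph{The group $K$.}
Let $J_0,\dots,J_4$ be copies of $S_6$, and let $K$ be their amalgam over the common subgroup $S_4$. Let $\pi\colon K\to S_6$ be the map which is the identity on each copy. Write $x_i,\sigma_i\in J_i$ for the copies of $(5\,6)$ and $\sigma$. The $x_i$ centralize $S_4$. By the normal form theorem they generate a free product of five groups of order $2$. Hence the elements
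\[
e_i=x_ix_0\in\ker\pi\qquad(1\le i\le4)
\]
freely generate a free group which centralizes $S_4$. Both $x_i$ and $x_0$ conjugate $e_i$ to $e_i^{-1}$.

Define an endomorphism $\theta$ of $K$ as follows. On $J_0$ it is the identity. For $i=1,2$, it is $y\mapsto e_i^{40}ye_i^{-40}$ on $J_i$, and it is the canonical isomorphism $J_{i+2}\to J_i$ on $J_{i+2}$. All these maps are the identity on $S_4$, so $\theta$ is well defined. We have $\pi\circ\theta=\pi$, and for $i=1,2$,
\begin{equation}\label{eq:theta}
\theta(e_i)=e_i^{40}x_ie_i^{-40}x_0=e_i^{81},\qquad\theta(e_{i+2})=e_i .
\end{equation}

\paragraph{The group $M$.}
Let
\[
M=\{(y,h)\in K\times H\mid\pi(y)=\chi(h)\}.
\]
This is a subgroup of finite index in $K\times H$, and it projects onto $K$ with kernel $1\times\ker\chi$. It is torsion-free, because $H$ is torsion-free and $\pi$ is injective on finite subgroups of $K$.

We embed $A$ in $M$ by $a\mapsto(\rho(a),a)$. We write $e_i$ also for $(e_i,1)\in M$, and we put $k_i=(\sigma_i,k)\in M$. Each $k_i$ centralizes $P(-1,1)\le A$. The map $\theta\times\varphi_H$ sends $M$ into itself, and it restricts to $\varphi$ on $A$.

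\begin{defn}
Set
\[
\Lambda=\Delta*_AM,\qquad\Gamma=\langle\Lambda,u\mid ua_1u^{-1}=e_1,\ ua_2u^{-1}=e_2\rangle .
\]
\end{defn}

Thus $\Gamma$ is an HNN extension of $\Lambda$ which identifies the free groups $A$ and $E=\langle e_1,e_2\rangle$. It is torsion-free, since $\Delta$ and $M$ are.

\subsection{The Colorable HHG Structure}\label{subsec:complex}

\begin{prop}\label{prop:geometry}
The group $\Gamma$ acts geometrically on a $3$-dimensional CAT(0) cube complex $X$ and respects a $\Xi$-coloring of $X$, for a graph $\Xi$ with ten vertices.
\end{prop}

\begin{proof}
Let $T$ be the barycentric subdivision of $T_h$. We build complexes for $H$, $K$, $\Lambda$ and $\Gamma$ in turn, and then color the last one.

\subsubsection*{Step 1: the groups $H$, $K$ and $M$}

The group $H$ acts on $T$ through the retraction $H\to A$ which kills $k$. It also acts on its Bass--Serre tree $T_H$, which is locally finite because $P(-1,1)$ has finite index in $A$. The vertex stabilizer $A$ acts geometrically on $T$. So $H$ acts geometrically on $T\times T_H$.

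Let $V$ be the barycentric subdivision of the Cayley tree of $E$ with respect to $e_1,e_2$. The group $E^+=\langle x_0,x_1,x_2\rangle=E\rtimes\langle x_0\rangle$ acts geometrically on $V$, and each of $x_0,x_1,x_2$ fixes a vertex. Let $S_4$ act trivially on $V$.

We may view $K$ as the fundamental group of a star of groups. The center carries $S_4\times E^+$ and the leaves carry $J_0,\dots,J_4$. The edge groups are $S_4\times\langle x_i\rangle$ for $i\le2$, and $S_4$ for $i=3,4$. Each edge group fixes a vertex of $V$, so in the Bass--Serre tree we can blow up the central vertices to copies of $V$. This gives a tree $T_K\supseteq V$ on which $K$ acts geometrically, and in which \emph{distinct translates of $V$ are disjoint}.

Put $Z=T_K\times T_H$. Then $K\times H$, and hence $M$, acts geometrically on $T\times Z$. The subgroup $A\le M$ acts on $T$ in the original way and fixes a vertex $z_0\in Z$. The subgroup $E$ acts trivially on $T$ and on $T_H$, and it preserves $V$.

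\subsubsection*{Step 2: the groups $\Lambda$ and $\Gamma$}

Apply Fact \ref{fact:gluing} to the subcomplexes $T\times\{v_0\}\subseteq T\times T_v$ and $T\times\{z_0\}\subseteq T\times Z$. The actions of $\Delta$ and $M$ on $T$ agree on $A$, so they define an action of $\Lambda$ on $T$. The resulting complex is therefore a product $T\times Y$ with a diagonal, geometric action of $\Lambda$. Here $Y$ consists of disjoint copies of $T_v$ and of $Z$, joined by the translates of an edge from $v_0$ to $z_0$.

In $T\times Y$, the group $A$ acts geometrically on the convex subcomplex $T\times\{v_0\}$. For a vertex $w\in T_H$, the group $E$ acts geometrically on the convex subcomplex $\{o\}\times V\times\{w\}\subseteq T\times Z$. Both are subdivided Cayley trees, so $a_i\mapsto e_i$ induces an equivariant isomorphism between them. Fact \ref{fact:gluing} now gives a $3$-dimensional CAT(0) cube complex $X$ on which $\Gamma$ acts geometrically.

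The complex $X$ consists of disjoint copies of $T\times Y$, which we call \emph{blocks}, joined by \emph{strips} $T\times[0,1]$. The blocks are indexed by $\Gamma/\Lambda$. The exponent sum of $u$ gives each block a parity $n\in\Z/2$, and every strip joins blocks of opposite parities. Each strip has an \emph{$A$-end}, which is a translate of $T\times\{v_0\}$, and an \emph{$E$-end}, which is a translate of $\{o\}\times V\times\{w\}$.

\subsubsection*{Step 3: the coloring}

In a block of parity $n$, color the edges as follows:
\begin{itemize}
\item $\mathsf h_n$ for the edges in the direction of $T$;
\item $\mathsf h_{n+1}$ for the edges in a $T_K$-direction which project into a translate of $V$;
\item $\mathsf p_n$ for the other edges in a $T_K$-direction;
\item $\mathsf f_n$ for the edges in a $T_H$-direction;
\item $\mathsf r_n$ for all remaining edges.
\end{itemize}
If the $A$-end of a strip lies in a block of parity $n$, then both ends of the strip have color $\mathsf h_n$. Give the edges crossing this strip the color $\mathsf u_n$. Opposite edges of every square now have the same color.

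Let $\Xi$ have these ten colors as its vertices, and the following edges, for $n\in\Z/2$:
\[
\mathsf h_n\mathsf h_{n+1},\quad\mathsf h_n\mathsf p_n,\quad\mathsf h_n\mathsf f_n,\quad\mathsf h_n\mathsf r_n,\qquad
\mathsf f_n\mathsf h_{n+1},\quad\mathsf f_n\mathsf p_n,\qquad\mathsf h_n\mathsf u_n .
\]
The coloring is equivariant when $\Gamma$ acts on $\Xi$ by adding the exponent sum of $u$ to all indices.

Let $x$ be a vertex of a block of parity $n$. The colors at $x$ are among $\mathsf h_n$, $\mathsf h_{n+1}$, $\mathsf p_n$, $\mathsf f_n$, $\mathsf r_n$, $\mathsf u_n$ and $\mathsf u_{n+1}$. The squares at $x$ are exactly the following.
\begin{itemize}
\item Each $\mathsf h_n$-edge spans a square with each edge in the direction of $Y$. These are the edges of colors $\mathsf h_{n+1},\mathsf p_n,\mathsf f_n,\mathsf r_n$.
\item The vertex $x$ lies in at most one copy of $T\times Z$. There, each $\mathsf f_n$-edge spans a square with each edge of color $\mathsf h_{n+1}$ or $\mathsf p_n$.
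\item A $\mathsf u_n$-edge at $x$ crosses a strip whose $A$-end contains $x$. It spans a square with each edge of that end at $x$, and these are all the $\mathsf h_n$-edges at $x$.
\item A $\mathsf u_{n+1}$-edge at $x$ crosses a strip whose $E$-end contains $x$. It spans a square with each edge of that end at $x$. Since distinct translates of $V$ are disjoint, these are all the $\mathsf h_{n+1}$-edges at $x$.
\end{itemize}
The pairs of colors in this list are precisely the edges of $\Xi$ between the seven colors which can occur at $x$. So we have a $\Xi$-coloring.
\end{proof}

\subsection{Proof of Non-Hopficity}\label{subsec:proof}

Let $D=P(0,1)$, and let $D^+$ be the stabilizer in $\Delta$ of the set $\{v_0,v_1\}$. By Proposition \ref{prop:lattice}(1) and (3), $\Delta$ is transitive on the oriented edges of $T_v$. Its action on the barycentric subdivision therefore gives a splitting
\[
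\Delta=A*_DD^+ .
\]
Fix $g\in D^+$ exchanging $v_0$ and $v_1$, and put $c=\varphi(g)$.

\begin{lem}\label{lem:stretch}
We have $\varphi(D)\le P(0,81)$, and $cv_j=v_{81-j}$ for $0\le j\le81$.
\end{lem}

\begin{proof}
Recall that $\varphi(A)\le A$ and $\varphi(b)=b^{81}$. Since $D=A\cap bAb^{-1}$, the group $\varphi(D)$ fixes $v_0$ and $v_{81}$. Since $b^{-1}g$ and $gb$ lie in $A$, so do $b^{-81}c$ and $cb^{81}$. Hence $c$ exchanges $v_0$ and $v_{81}$, and so reverses the segment between them.
\end{proof}

We bend $\varphi$ along this splitting. In $\Lambda$, put
\[
s_3=b^2k_3b^{-2},\qquad s_4=b^6k_4b^{-6},\qquad s=s_3s_4 .
\]
Since the $k_i$ centralize $P(-1,1)$,
\begin{equation}\label{eq:commute}
s_3\text{ centralizes }P(1,3),\qquad s_4\text{ centralizes }P(5,7),\qquad s\text{ centralizes }P(1,7).
\end{equation}

\begin{lem}\label{lem:Phi}
There is an endomorphism $\Phi$ of $\Gamma$ with
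\[
\Phi|_M=\theta\times\varphi_H,\qquad\Phi(d)=s\varphi(d)s^{-1}\quad(d\in D^+),\qquad\Phi(u)=u .
\]
It is not injective.
\end{lem}

\begin{proof}
We have $\Lambda=M*_A(A*_DD^+)=M*_DD^+$. The first formula restricts to $\varphi$ on $A$, and so on $D$. The second also restricts to $\varphi$ on $D$, because $s$ centralizes $\varphi(D)$ by Lemma \ref{lem:stretch} and \eqref{eq:commute}. So $\Phi$ is defined on $\Lambda$. By \eqref{eq:theta}, it sends the relation $ua_iu^{-1}=e_i$ to $ua_i^{81}u^{-1}=e_i^{81}$, which holds in $\Gamma$. So $\Phi$ is defined on $\Gamma$.

The element $e_3^{81}e_1^{-1}$ is nontrivial, since the $e_i$ freely generate a subgroup of $M\le\Gamma$. By \eqref{eq:theta}, its image is $e_1^{81}e_1^{-81}=1$.
\end{proof}

\begin{prop}\label{prop:onto}
The endomorphism $\Phi$ is surjective.
\end{prop}

\begin{proof}
Let $I=\Phi(\Gamma)$.

\subsubsection*{Step 1: $I$ contains $A$ and the kernel of $M\to K$}

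The group $I$ contains $u$, and it contains $e_i=\Phi(e_{i+2})$ for $i=1,2$. Hence it contains $A=u^{-1}Eu$. It also contains $k_0=\Phi(k_0)$. The subgroup $\langle A,k_0\rangle$ is the graph of the map $\chi\colon H\to S_6=J_0$, so it contains $1\times\ker\chi$.

Consequently $I\cap M$ is the full preimage in $M$ of a subgroup $K_I\le K$. Since $\Phi(M)\le I\cap M$, we have
\[
K_I\ \ge\ \theta(K)\ \ge\ \langle J_0,J_1,J_2\rangle .
\]

\subsubsection*{Step 2: $I$ contains $\Delta^+$}

The group $P(0,7)$ lies in $A\le I$ and is centralized by $s$. By Lemma \ref{lem:stretch}, $cP(0,7)c^{-1}=P(74,81)$. Conjugating $P(0,7)$ by $\Phi(g)=scs^{-1}\in I$ therefore gives
\begin{equation}\label{eq:far}
s\,P(74,81)\,s^{-1}\le I .
\end{equation}
The subgroup $P(1,81)$ of $P(74,81)$ is centralized by $s$, so $P(1,81)\le I$. By Lemma \ref{lem:generation}, this group and $A=P(0,0)$ generate $\Delta^+$.

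\subsubsection*{Step 3: $K_I$ contains $J_3$}

The subgroup $P(5,81)$ of $P(74,81)$ is centralized by $s_4$. So \eqref{eq:far} gives $s_3P(5,81)s_3^{-1}\le I$. By \eqref{eq:commute} and Step 2, also $s_3P(1,3)s_3^{-1}=P(1,3)\le I$. Lemma \ref{lem:generation} now gives
\[
s_3\Delta^+s_3^{-1}\le I .
\]
As $b^2\in\Delta^+\le I$, it follows that $k_3\Delta^+k_3^{-1}\le I$. In particular $k_3Ak_3^{-1}\le I\cap M$, so $K_I$ contains $\sigma_3S_4\sigma_3^{-1}$. It also contains $S_4$, and hence $J_3$ by \eqref{eq:S6}. By Step 1 we get $k_3\in I$, and so $s_3\in I$.

\subsubsection*{Step 4: $K_I$ contains $J_4$}

Since $s_3\in I$, the inclusion \eqref{eq:far} gives $s_4P(74,81)s_4^{-1}\le I$. Also $s_4P(5,7)s_4^{-1}=P(5,7)\le I$. By Lemma \ref{lem:generation}, $s_4\Delta^+s_4^{-1}\le I$. As $b^6\in\Delta^+$, the argument of Step 3 gives $J_4\le K_I$ and $s_4\in I$.

\medskip
We have shown that $K_I=K$, so $M\le I$. Since $s\in I$, we also have $c=s^{-1}\Phi(g)s\in I$. This element moves $v_0$ the odd distance $81$, so $\Delta=\langle\Delta^+,c\rangle\le I$. Thus $I$ contains $M$, $\Delta$ and $u$, which generate $\Gamma$.
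\end{proof}

\begin{mainthm}
There is a torsion-free colorable HHG which is not Hopfian. It acts freely and cocompactly on a $3$-dimensional CAT(0) cube complex.
\end{mainthm}

\begin{proof}
The group $\Gamma$ is torsion-free, so the geometric action of Proposition \ref{prop:geometry} is free. By Propositions \ref{prop:geometry} and \ref{prop:criterion}, $\Gamma$ is a colorable HHG. By Lemma \ref{lem:Phi} and Proposition \ref{prop:onto}, it is not Hopfian.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
The group $\Gamma*\Z$ acts geometrically on a tree of copies of $X$ joined by edges. Give the joining edges a new color which is adjacent to no other, and let the factor $\Z$ act trivially on the colors. By Proposition \ref{prop:criterion}, $\Gamma*\Z$ is a colorable HHG.

Sambusetti \cite{Sa} proved that a nontrivial free product other than $\Z/2*\Z/2$ is growth tight: for every finite generating set $S$, its growth rate is strictly larger than that of any proper quotient with respect to the image of $S$. As he observed, this prevents a non-Hopfian free product from attaining a least growth rate. Here the endomorphism $\Psi=\Phi*\mathrm{id}$ is onto and not injective. So for every finite generating set $S$ of $\Gamma*\Z$, the generating set $\Psi(S)$ has strictly smaller growth rate.
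\end{proof}

\begin{rem}
The group $H$ serves only to remove torsion. One may instead take $M=K\times A$, with the same embedding of $A$, with $k_i=(\sigma_i,1)$, with the endomorphism $\theta\times\varphi$, and with $Z=T_K$. In Step 1 of Proposition \ref{prop:onto}, the image then contains $A$ and $S_4\times1$, and hence the kernel of $M\to K$. The rest of the argument is unchanged. This gives a non-Hopfian colorable HHG with torsion which acts geometrically on a CAT(0) square complex.
\end{rem}

\end{document}
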